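\documentclass[11pt, reqno]{amsart}
\usepackage[margin=2.75cm]{geometry}
\usepackage{amsmath, amssymb, amsthm, esint}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\bRic}{\mathbf{Ric}}
\newcommand{\bD}{\mathbf{\Delta}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\RCD}{\operatorname{RCD}}

\begin{document}

\title[Bishop's inequality with scalar curvature]{Bishop's inequality with scalar curvature and Bray's volume bound on singular spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C23; Secondary 53C20, 53C21, 53C24.}
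\keywords{volume comparison, scalar curvature, RCD space, Gromov--Hausdorff stability, Bray's conjecture}

\begin{abstract}
We prove that, under an arbitrary lower Ricci bound, a scalar curvature bound $R\ge\sigma$ controls the volume of every ball of a definite size, with the sharp coefficient:
$$|B_p(r)|\le \omega_nr^n\Bigl(1-\frac{\sigma r^2}{6(n+2)}+Cr^{2+2\alpha}\Bigr).$$
Here $\alpha=\alpha(n)>0$, and $C$ depends only on $n$ and the two lower bounds. The inequality holds on every noncollapsed $\RCD(K,n)$ space whose scalar curvature, in Gromov's volumic sense, is at least $\sigma$ almost everywhere. Consequently, Gromov's condition is stable under noncollapsed Gromov--Hausdorff convergence of such spaces. We also prove Bray's volume conjecture, with rigidity, in this class. The proofs do not use Ricci flow.
\end{abstract}
\maketitle

\section{Introduction}

Bishop's theorem bounds the volume of every ball in a complete Riemannian manifold using only a lower bound for the Ricci curvature. The scalar curvature $R$ gives finer information, but only infinitesimally. If $\omega_n$ is the volume of the Euclidean unit ball, then
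\begin{equation}\label{eq:gray}
|B_p(r)|=\omega_nr^n\Bigl(1-\frac{R(p)}{6(n+2)}r^2+O(r^4)\Bigr),
\end{equation}
where the remainder involves the full curvature tensor and its derivatives \cite{Gray}. One would like to know how much of \eqref{eq:gray} survives at a definite scale, and for the total volume, when only lower curvature bounds are available.

For the total volume, Bray \cite{Bray} found the answer in dimension three and conjectured the following statement. It was proved by Jiang, Li and Wang \cite{JLW} using Perelman's entropy; see also \cite{FY} for the equality case.

\begin{theorem}[Bray's conjecture \cite{Bray, JLW}]\label{thm:JLW}
For $n\ge3$ there is $\varepsilon_n>0$ such that a closed $n$-manifold with $\Ric\ge(n-1)g$ and $R\ge n(n-1)(1+\varepsilon)$, $0\le\varepsilon\le\varepsilon_n$, has volume at most $(1+\varepsilon)^{-n/2}|\mathbb S^n|$.
\end{theorem}

Earlier, Yuan \cite{Yuan} had treated metrics $C^2$-close to the round one, and Zhang \cite{Zhang} had treated metrics with an upper Ricci bound.

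For balls, Kwong \cite{Kwong} proved a refinement of Bishop's inequality that reproduces the coefficient in \eqref{eq:gray}. His argument rests on the invariance of the Liouville measure, so it controls the average over all centres in a closed manifold. Estimates for individual balls are contained in the solutions of Gromov's volume growth conjecture \cite{Antonelli, Ge, KZ} and in the integral curvature bounds of Xu \cite{Xu} and Hu, Huang and Liu \cite{HHL}. These concern smooth manifolds and have unspecified dimensional constants.

The exact coefficient matters because it can serve as a definition. For an $n$-dimensional metric space with its Hausdorff measure, put
$$
D(p,r)=1-\frac{|B_p(r)|}{\omega_nr^n},\qquad \Sc(p)=6(n+2)\liminf_{r\to0}\frac{D(p,r)}{r^2}.
$$
This is Gromov's volumic scalar curvature \cite{Gromov}; see \cite{WW} for its relation to distributional notions. A bound $\Sc\ge\sigma$ gives no control of the radius at which it becomes visible, so there is no evident reason for it to pass to limits. Deng's stability theorem \cite{Deng} assumes such control. Our first result shows that the control is automatic on noncollapsed $\RCD(K,n)$ spaces. This class contains the complete manifolds with $\Ric\ge Kg$, their noncollapsed limits, and $n$-dimensional Alexandrov spaces. Throughout, $n\ge3$.

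\begin{theorem}[Theorem~\ref{thm:balls}]\label{thm:intro-balls}
There are $\alpha,C>0$, depending only on $n$, with the following property. Let $X$ be a noncollapsed $\RCD(K,n)$ space with $\Sc\ge\sigma$ almost everywhere, and let $\Lambda>0$ satisfy $\Lambda\ge\max\{|K|,|\sigma|\}$. Then, for every $p\in X$ and $0<r\le\Lambda^{-1/2}$,
\begin{equation}\label{eq:main}
|B_p(r)|\le\omega_nr^n\Bigl(1-\frac{\sigma r^2}{6(n+2)}+C(\Lambda r^2)^{1+\alpha}\Bigr).
\end{equation}
\end{theorem}

To our knowledge, \eqref{eq:main} is new even for smooth manifolds.

\begin{remark}
For $n\ge4$, multiply $\mathbb R^{n-4}$ by a two-sphere of curvature $\Lambda$ and a hyperbolic plane of curvature $-\Lambda$. The product is scalar-flat. Its volume ratio is $1+c(\Lambda r^2)^2+\cdots$ with $c>0$, and is unbounded as $\Lambda r^2\to\infty$. So neither the error term nor its dependence on the Ricci bound can be removed.
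\end{remark}

\begin{theorem}[Corollary~\ref{cor:stable}]\label{thm:intro-stable}
For fixed $K,\sigma$ and $v>0$, the pointed noncollapsed $\RCD(K,n)$ spaces with $\Sc\ge\sigma$ and $|B_p(1)|\ge v$ form a compact class in the pointed Gromov--Hausdorff topology.
\end{theorem}

Bray's conjecture now makes sense as a statement about volumes alone, and it holds in that form. Near the sphere, any lower Ricci bound suffices.

\begin{theorem}[Theorem~\ref{thm:sphere} and Corollary~\ref{cor:bray}]\label{thm:intro-bray}
Let $X$ be a noncollapsed $\RCD(K,n)$ space.
\begin{enumerate}
\item If $\Sc\ge n(n-1)$ almost everywhere and $d_{GH}(X,\mathbb S^n)\le\delta(n,K)$, then $|X|\le|\mathbb S^n|$.
\item If $K=n-1$ and $\Sc\ge n(n-1)(1+\varepsilon)$ almost everywhere, where $0\le\varepsilon\le\varepsilon(n)$, then $|X|\le(1+\varepsilon)^{-n/2}|\mathbb S^n|$.
\end{enumerate}
In both cases equality holds only for the corresponding round sphere.
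\end{theorem}

The positive constants $\delta(n,K)$ and $\varepsilon(n)$ come from a compactness argument. We do not determine the optimal range in Bray's conjecture, or the optimal $\alpha$.

The proof of Theorem~\ref{thm:intro-balls} has three ingredients. The first is a formula for the volume of a ball in a nearly flat smooth metric. It combines the Riccati identity used in \cite{Kwong} with the Bianchi identity, which takes the place of averaging over centres. The second is a smoothing estimate. If $D(p,1)\le\delta$, then in harmonic coordinates the metric is within about $\delta^{1/2}$ of the Euclidean metric, but within $o(\delta)$ of its own mollification in $L^1$. The third is a monotonicity argument along geodesics from $p$, which transfers the smooth formula even when $p$ is singular. The construction of coordinates from distance functions goes back to Cheeger and Colding \cite{CC}; see also \cite{CJN}. Bru\`e, Mondino and Semola \cite{BMS} used harmonic coordinates to study the first-order term of the volume of balls.

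Theorem~\ref{thm:intro-bray} uses the map to the sphere given by the first eigenfunctions \cite{HP}. We recover from it the classical second variation of the total scalar curvature, with errors that stay controlled on singular spaces.

Section~\ref{sec:riccati} contains the notation and the smooth formula. Section~\ref{sec:smooth} compares a space with its smoothing. The theorems are proved in Section~\ref{sec:app}.

\section{A volume formula from Riccati analysis}\label{sec:riccati}

A \emph{space} means a noncollapsed $\RCD(K,n)$ space $(X,d,m)$. Thus $m=\mathcal H^n$, and we write $|A|=m(A)$ and $d_p=d(p,\cdot)$. We use the standard analysis on such spaces: Poincar\'e, Sobolev and Harnack inequalities, heat kernel bounds \cite{JLZ}, interior gradient estimates \cite{Jiang}, and cutoff functions with bounded Laplacian \cite{MN}. We also need the following facts.

\smallskip
\noindent\textbf{(F1)} \cite{DPG} Pointed spaces with $|B_p(1)|\ge v>0$ form a compact class, on which volumes of balls are continuous. When the Ricci bound is almost zero, a ball of almost Euclidean volume is, in its interior, Gromov--Hausdorff close to a Euclidean ball. If $K=n-1$ and $|X|\ge|\mathbb S^n|$, then $X=\mathbb S^n$. If $K=-\delta\ge-1$, then $\bD d_p^2\le(2n+C\delta d_p^2)m$, and $D(p,r)+C\delta r$ is nonnegative and nondecreasing for $r\le1$.

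\smallskip
\noindent\textbf{(F2)} \cite{Gigli, Han, BG} The tangent module has dimension $n$. Test functions have an $L^2$ Hessian with $\tr\nabla^2f=\Delta f$, and Bochner's formula defines measures $\bRic(\nabla f,\nabla h)$. Their singular parts form a nonnegative bilinear form. Their densities are $\Ric(\nabla f,\nabla h)$ for a measurable tensor $\Ric\ge Kg$. We put $R=\tr\Ric$.

\smallskip
\noindent\textbf{(F3)} \cite{CJN, BNS, HP} Let $\theta=\frac{n+1}{n+2}$. Suppose that $K\ge-\epsilon$, that $u\colon B_p(4)\to\mathbb R^n$ is harmonic, and that $a^{ij}=\langle\nabla u^i,\nabla u^j\rangle$ satisfies $\fint|a-I|\le\epsilon$, where $\epsilon=\epsilon(n)$ is small. Then $u$ maps $B_p(1)$ homeomorphically onto an open set containing the ball of radius $\frac12$ about $u(p)$, and $d(x,y)\le C|u(x)-u(y)|^\theta$ there. By the area formula, $u$ sends $\sqrt{\det a}\,m$ to Lebesgue measure.

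\smallskip
If $\Ric\ge-\Lambda g$ and $R\ge\sigma>-n\Lambda$, then the tensor $\Ric_0=\frac{\sigma+n\Lambda}{R+n\Lambda}(\Ric+\Lambda g)-\Lambda g$ satisfies
\begin{equation}\label{eq:ric0}
\tr\Ric_0=\sigma,\qquad |\Ric_0|\le C(\Lambda+|\sigma|),\qquad \bRic\ge\Ric_0\,m.
\end{equation}

\begin{lemma}\label{lem:smooth}
Let $g$ be a smooth metric on a Euclidean ball, with $\|g-I\|_{C^3}\le A$ and $|\Ric|\le B$, where $A^2\le B\le A\le A_0(n)$. For a relatively compact metric ball $B_x(r)$ with $r\le1$, put $M(s)=\int_{B_x(s)}R$. Then
$$
D(x,r)=\frac1{2\omega_nr^n}\int_0^rt^{n-2}\int_0^ts^{2-n}M(s)\,ds\,dt+\Sigma+O(AB),\qquad 0\le\Sigma\le CA^2r^4.
$$
In particular, $R\ge\sigma$ implies $D(x,r)\ge\frac{\sigma r^2}{6(n+2)}-CAB$, and $R\le\sigma$ implies $D(x,r)\le\frac{\sigma r^2}{6(n+2)}+CA^2r^4+CAB$.
\end{lemma}

\begin{proof}
The map $\exp_x$ is $C^1$-close to a translation, so there is no cut locus. Let $F$ be the polar Jacobian and $S$ the shape operator of the distance spheres, so that $S=I/s+O(As)$ at radius $s$. Integrating the traced Riccati equation twice gives
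$$
\log\frac{F(t)}{t^{n-1}}=-\int_0^t\frac{s(t-s)}t\Bigl(\Ric(\partial_s,\partial_s)+|S-I/s|^2\Bigr)ds.
$$
The right side is $O(B)$, so exponentiating it costs $O(B^2)$. The second term in the integrand produces $\Sigma$.

Now apply the divergence theorem to the vector field $(\Ric-\frac R2g)(\frac12\nabla d_x^2)$. By the Bianchi identity, its divergence is $(1-\frac n2)R+O(AB)$. Hence
$$
s^{2-n}\int_{\partial B_x(s)}\Ric(\partial_s,\partial_s)=\tfrac12\bigl(s^{2-n}M(s)\bigr)'+O(ABs).
$$
Integrate the first identity over directions, insert the second, and integrate by parts in $s$. A final integration against $t^{n-1}dt$ proves the formula. Since $|B_x(s)|=(1+O(A))\omega_ns^n$ and $|R|\le CB$, the last assertions follow.
\end{proof}

\section{Comparison with a smooth metric}\label{sec:smooth}

In this section $K=-\delta$, with $\delta>0$ small, and $|B_p(1)|\ge\omega_n/2$. We use parameters
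$$
\delta^\beta\le s\le\tau\le\tau_n,\qquad \eta=\delta\sqrt s,
$$
where $\beta$ and $\tau_n$ are small dimensional constants. The number $s$ is the smoothing scale, and $\tau$ measures the distance to $\partial B_p(1)$.

We write $f\lesssim h$ if $f\le C\tau^{-C}h$ with $C=C(n)$, and $f=O(h)$ if $|f|\lesssim h$. No exponent depends on $\beta$. We may therefore choose $\beta$ so that $\delta^cs^{-C}\le s$ for each of the finitely many pairs of positive dimensional constants $c,C$ that occur. Estimates hold on balls $B_p(L)$ with $L=1-C\tau$, where $C$ increases finitely many times.

\begin{lemma}\label{lem:dirichlet}
Suppose that $\operatorname{Lip}f\lesssim1$ and that $\bD f-cm$ has total variation $\lesssim\mu\le1$, where $c\in\{0,2n\}$. Then $f=h+w$, where $\Delta h=c$, $\operatorname{Lip}h\lesssim1$, and
$$\|w\|_{W^{1,1}}+\|\nabla w\|_2^2\lesssim\mu,\qquad\|w\|_\infty\lesssim\mu^{1/(n+1)}.$$
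\end{lemma}

\begin{proof}
Solve the Dirichlet problem for $h$ with the boundary values of $f$. The maximum principle gives $|w|\lesssim1$, and testing with $w$ bounds $\|\nabla w\|_2^2$. Solutions of $\Delta\varphi=\dv V$ with $|V|\le1$ and zero boundary values satisfy $|\varphi|\lesssim1$, by Stampacchia's truncation argument. Duality gives the $W^{1,1}$ bound. In the interior $\operatorname{Lip}w\lesssim1$, and balls of radius $t$ have volume at least $t^n/C$. This gives the last bound.
\end{proof}

\begin{definition}
A \emph{$\delta$-chart} is a harmonic map $u\colon B_p(L)\to\mathbb R^n$ with $u(p)=0$ such that, for $a^{ij}=\langle\nabla u^i,\nabla u^j\rangle$ and $H=a-I$,
$$
\int\bigl(|H|^2+|\nabla^2u|^2\bigr)dm+\sum_{i,j}|\bRic(\nabla u^i,\nabla u^j)|(B_p(L))\lesssim\delta.
$$
\end{definition}

\begin{proposition}\label{prop:chart}
If $D(p,1)\le\delta$ and $\tau\le1/\log(1/\delta)$, then a $\delta$-chart exists.
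\end{proposition}

\begin{proof}
We first find other centres with small deficit. Let $G(t,|z|)$ be the Euclidean heat evolution of the indicator function of $\{|z|<1-\tau\}$. It is radially decreasing, so Laplacian comparison gives $(\partial_t-\bD)G(t,d_y)\le C\delta t^{-1/2}$. If $P_t$ is the heat semigroup and $p_t$ its kernel, it follows that $P_t\mathbf 1_{B_y(1-\tau)}(p)\ge G(t,d(p,y))-C\delta$.

Take $t=\tau^4$ and integrate over $y\in B_p(1)$. We have $|D(p,r)|\le C\delta$ for $r\le1$, and the integral of $G$ outside the unit ball is at most $C\delta$. Therefore
$$\int p_t(p,q)D(q,1-\tau)\,dm(q)\le C\delta.$$
Since $D\ge-C\delta$, the lower heat kernel bound shows that $|D(\cdot,1-\tau)|$ has average at most $C\delta$ on $B_p(2\tau^2)$. After rescaling, this ball is almost Euclidean by (F1). By Markov's inequality we can choose points $q_1,\dots,q_n$ with $D(q_i,1-\tau)\le C\delta$ that correspond, up to distance $\tau^2/(100n)$, to $\tau^2$ times an orthonormal basis. Put $q_0=p$.

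For $q=q_i$ and $\varphi=((1-\tau)^2-d_q^2)_+$, integration by parts gives
$$
\int\varphi\,d(2nm-\bD d_q^2)=\int_{B_q(1-\tau)}(2n\varphi-4d_q^2)\,dm\le C\delta,
$$
because the corresponding Euclidean integral vanishes. By Laplacian comparison,
\begin{equation}\label{eq:lapd}
|\bD d_q^2-2nm|(B_p(L))\lesssim\delta.
\end{equation}
Write $d_{q_i}^2=h_i+w_i$ as in Lemma~\ref{lem:dirichlet}. From $|\nabla d_q^2|^2=4d_q^2$ we get $\||\nabla h_i|^2-4h_i\|_1\lesssim\delta$. Test the identity
$$
\tfrac12\bD(|\nabla h_i|^2-4h_i)=|\nabla^2h_i-2g|^2m+\bRic(\nabla h_i,\nabla h_i)
$$
with a cutoff function. Since $\bRic\ge-\delta g\,m$, both terms on the right have total variation $\lesssim\delta$. The harmonic functions $v^i=h_0-h_i$ thus satisfy the required Hessian and Ricci bounds. For the latter, use the Cauchy--Schwarz inequality for $\bRic+\delta g\,m$.

We have $v^i=d_p^2-d_{q_i}^2+O(\delta^{1/(n+1)})$. So, for every unit vector $\xi$, the function $\xi\cdot v$ has oscillation at least $\tau^4$ on $B_p(\tau^2)$. As $\operatorname{Lip}v\lesssim1$, the Poincar\'e inequality shows that the mean $\bar a$ of the Gram matrix of $v$ satisfies $I\lesssim\bar a$. Set $u=\bar a^{-1/2}(v-v(p))$. Then $H$ has mean zero and $\|\nabla H\|_2^2\lesssim\delta$, so $\|H\|_2^2\lesssim\delta$.
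\end{proof}

\begin{lemma}\label{lem:homeo}
A $\delta$-chart satisfies $H\lesssim\sqrt\delta\,I$ and $\bigl||u|-d_p\bigr|\le\tau$. It is a homeomorphism onto an open set containing $\{|x|<1-C\tau\}$, and $d(x,y)\lesssim|u(x)-u(y)|^\theta$.
\end{lemma}

\begin{proof}
Since $\bD a(\xi,\xi)\ge-2\delta\,a(\xi,\xi)m$, the mean value inequality gives first $|a|\lesssim1$ and then $H\lesssim\sqrt\delta\,I$. Thus $f=d_p^2-|u|^2$ satisfies $-f\lesssim\sqrt\delta$, $f(p)=0$ and $\bD f\le(C\delta-2\tr H)m$.

The Dirichlet potential of $C\delta-2\tr H$ is $O(\delta+\|H\|_n)=O(\delta^{1/n})$. Subtract it from $f$, and apply the weak Harnack inequality along chains of at most $C\log(1/\tau)$ balls starting at $p$. Since $\operatorname{Lip}f\lesssim1$, we get $|f|\lesssim\delta^c$ with $c=c(n)>0$. Hence $\bigl||u|-d_p\bigr|\le\tau$.

By (F3), applied at scale $\tau$, the map $u$ is a local homeomorphism. It is proper over $\{|x|<L\}$, and so it is a trivial covering of that ball. The connected set $B_p(L-\tau)$ lies in one sheet. This and (F3) prove the remaining claims.
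\end{proof}

We identify the ball with its image under $u$. Then $dx=J\,dm$, where $J=\sqrt{\det a}$, and $\Delta\varphi=a^{ij}\partial_{ij}\varphi$ for smooth $\varphi$. Let $\phi_t$ be a radial mollifier at scale $t$, and let $H_t=\phi_t*(H\,dx)$. Define
$$
\tilde a=I+H_s,\qquad \tilde g=\tilde a^{-1},\qquad w=|a-\tilde a|.
$$
Tildes refer to the smooth metric $\tilde g$. In particular $d\tilde m=dx/\tilde J$ and $|m-\tilde m|\lesssim w\,m$. We also put
$$
\bar\Gamma^i_{kl}=\phi_s*\bigl(\nabla^2u^i(\nabla u^k,\nabla u^l)\,m\bigr),\qquad
Z^{ij}=\phi_s*\bigl(\langle\nabla^2u^i,\nabla^2u^j\rangle m\bigr)-\sum_{k,l}\bar\Gamma^i_{kl}\bar\Gamma^j_{kl}.
$$

\begin{proposition}\label{prop:smooth}
For a $\delta$-chart we have $\|\tilde g-I\|_{C^6}\lesssim\sqrt\delta$, $\int w\,dm\lesssim\eta$ and $\tilde\Delta x^i=O(\eta)$. Moreover,
\begin{equation}\label{eq:rictilde}
\widetilde{\Ric}_{ij}=\phi_s*\bRic(\nabla u^i,\nabla u^j)+Z^{ij}+O(\eta),\qquad -Z\lesssim\eta I.
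\end{equation}
In particular $|\widetilde{\Ric}|\lesssim\delta s^{-n}$, and Lemma~\ref{lem:smooth} applies to $\tilde g$ with $A^2\lesssim\delta$ and $AB\lesssim\eta$.
\end{proposition}

\begin{proof}
\emph{Step 1: first estimates.}
Points at Euclidean distance less than $t$ are at distance $\lesssim t^\theta$ in $X$. The Poincar\'e inequality on $X$ therefore gives
\begin{equation}\label{eq:L2}
\int|H-H_t|^2dm\lesssim t^{\theta(n+2)-n}\delta=\delta t\qquad(0<t\le\tau).
\end{equation}
By Bochner's formula, $\bD H$ has total variation $\lesssim\delta$. As a distribution it equals $\partial_{ij}(Ha^{ij}m)$. Thus the Euclidean Laplacian $\Delta_0$ satisfies
\begin{equation}\label{eq:flat}
\Delta_0(H\,dx)=\bD H-\partial_{ij}\bigl(H(a^{ij}-JI^{ij})\,m\bigr).
\end{equation}
The measure in parentheses also has total variation $\lesssim\delta$. Put $\ell=\delta^{1/(2n+20)}$. For $t\ge\ell$ we obtain $\|\Delta_0H_t\|_{C^6}\lesssim\delta t^{-n-8}\le\sqrt\delta$. Interior estimates give $\|H_t\|_{C^6}\lesssim\sqrt\delta$.

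\emph{Step 2: the $L^1$ estimate.}
Let $\Phi$ be a continuous function of polynomial growth that is smooth near $0$ and vanishes there to second order. Then $|\Phi(H)-\Phi(H_\ell)|\lesssim(|H|+|H_\ell|)|H-H_\ell|$. By \eqref{eq:L2},
\begin{equation}\label{eq:quad}
\Phi(H)\,m=\Phi(H_\ell)\,dx+\nu,\qquad\|\nu\|\lesssim\delta\sqrt\ell,
\end{equation}
where $\|\nu\|$ is the total variation. So \eqref{eq:flat} has the form $\Delta_0(H\,dx)=\mu+\partial_{ij}\nu^{ij}$, with $\|\mu\|\lesssim\delta$ and $\|\nu^{ij}\|\lesssim\delta\sqrt\ell$.

By Newton's theorem, $\phi_t-\phi_{t/2}=\Delta_0\psi_t$, where $\psi_t$ is supported in $\{|x|\le t\}$, $\|\psi_t\|_1\le Ct^2$ and $\|\partial^2\psi_t\|_1\le C$. Hence
$$\int|H_t-H_{t/2}|\,dx\lesssim\delta t^2+\delta\sqrt\ell.$$
Sum over dyadic scales from $s$ down to $\delta^2$, and use \eqref{eq:L2} at the last scale. This gives $\int w\,dx\lesssim\eta$. By \eqref{eq:L2} we also have $\int w|1-J|\,dm\lesssim\eta$. Thus $\int w\,dm\lesssim\eta$.

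\emph{Step 3: nonlinear expressions.}
We claim that, if $\Psi$ is a polynomial, then
\begin{equation}\label{eq:commute}
\bigl\|\phi_s*(\Psi(H)m)-\Psi(H_s)/\tilde J\bigr\|_{C^2}\lesssim\eta.
\end{equation}
Write $\Psi=JT+\Phi$, where $T$ is the affine Taylor polynomial of $\Psi/J$ at $0$. The first term mollifies exactly to $T(H_s)$. By \eqref{eq:quad}, the second mollifies to $\Phi(H_\ell)+O(\delta s)$ in $C^2$. Finally,
$$H_s-H_\ell=\phi_s*(H-H_\ell)+(\phi_s*H_\ell-H_\ell)=O(\sqrt\delta\,s)\quad\text{in }C^2.$$
So $\Phi(H_\ell)$ may be replaced by $\Phi(H_s)/\tilde J$, which proves the claim.

\emph{Step 4: curvature.}
Apply \eqref{eq:commute} to the three identities
$$
\partial_j(a^{ij}m)=0,\qquad\partial_{kl}(Ha^{kl}m)=\bD H,\qquad\partial_l(Ha^{kl}m)=\langle\nabla u^k,\nabla H\rangle m.
$$
The first gives $\|\tilde\Delta x^i\|_{C^1}\lesssim\eta$. The second then gives $\tilde\Delta H_s=\phi_s*\bD H+O(\eta)$. The third gives $\phi_s*(\langle\nabla u^k,\nabla H\rangle m)=\partial_kH_s+O(\delta)$. The formula
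$$
2\nabla^2u^i(\nabla u^k,\nabla u^l)=\langle\nabla u^k,\nabla H^{il}\rangle+\langle\nabla u^l,\nabla H^{ik}\rangle-\langle\nabla u^i,\nabla H^{kl}\rangle
$$
holds both on $X$ and for $\tilde g$. Hence $(\tilde\nabla^2x^i)_{kl}=\bar\Gamma^i_{kl}+O(\delta)$ and $\bar\Gamma=O(\sqrt\delta)$. Comparing Bochner's formula for $\tilde g$ with the mollified formula on $X$ proves the identity in \eqref{eq:rictilde}.

For the sign of $Z$, fix $x$ and a unit vector $\xi$. Let $Y=\nabla^2(\xi\cdot u)$ and $T=\sum\xi_i\bar\Gamma^i_{kl}(x)\nabla u^k\otimes\nabla u^l$. Mollifying $|Y|^2\ge2\langle Y,T\rangle-|T|^2$ at $x$ gives $-Z(\xi,\xi)\lesssim\delta^{3/2}$.
\end{proof}

The next comparison holds at the prescribed centre $p$, which may be singular.

\begin{proposition}\label{prop:upper}
Under the assumptions of Proposition~\ref{prop:chart}, suppose that $R\ge\sigma$ almost everywhere, where $|\sigma|\le\delta$. Then
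$$D(p,1)\ge\frac{\sigma}{6(n+2)}-C\tau\delta-O(\eta).$$
\end{proposition}

\begin{proof}
The tensor $\sum\nabla u^i\otimes\nabla u^i$ has the same eigenvalues as $a$. So \eqref{eq:ric0} gives $\sum_i\bRic(\nabla u^i,\nabla u^i)\ge(\sigma-C\delta|H|)m$. By Proposition~\ref{prop:smooth} and Lemma~\ref{lem:smooth},
\begin{equation}\label{eq:tildeD}
\widetilde\Ric\ge-(\delta+O(\eta))\tilde g,\qquad\tilde R\ge\sigma-O(\eta),\qquad\tilde D(0,t)\ge\frac{\sigma t^2}{6(n+2)}-O(\eta).
\end{equation}
Write $d=d_p$, $r=\tilde d(0,\cdot)$ and $e=d-r$. Lemma~\ref{lem:homeo} gives $-e\lesssim\sqrt\delta\,d$. Since $|\nabla r|^2\le1+Cw$, we also have
\begin{equation}\label{eq:radial}
\langle\nabla d,\nabla e\rangle\ge1-|\nabla r|\ge-Cw.
\end{equation}

\emph{Step 1: $e$ is small.}
Let $\rho=\delta^{1/(2n)}$ and $f=(-e-\sup_{B_p(\rho)}e_-)_+$, so that $f$ vanishes on $B_p(\rho)$. The vector field $(L-d)_+d^{1-n}\nabla d$ has divergence at most $-\frac12d^{1-n}$ on $\{0<d<L\}$. Pairing it with $\nabla f$ and using \eqref{eq:radial} gives $\int f\le C\rho^{1-n}\int w$. Thus
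$$\|e_-\|_1\lesssim\sqrt\delta\,\rho+\delta\rho^{1-n}=2\delta^{\frac12+\frac1{2n}}.$$
Put $\mu=\delta s^{-n}$. Both $\int(L-d)_+dm$ and $\int(L-r)_+dm$ are within $O(\mu)$ of their Euclidean value. Subtracting them gives $\|e_+\|_1\lesssim\delta^{\frac12+\frac1{2n}}$ as well.

The Riccati equation gives $\tilde\Delta r^2=2n+O(\mu)$, and so $\Delta r^2=2n+O(\mu+w)$. By \eqref{eq:lapd}, Lemma~\ref{lem:dirichlet} applies to $d^2-r^2$ with this $\mu$ and $c=0$. The harmonic part is bounded in the interior by its $L^1$ norm. We conclude that, on $\{d\ge\tau/2\}$,
\begin{equation}\label{eq:esmall}
\|e\|_\infty\lesssim\mu^{1/(n+1)},\qquad\|e\|_2^2\lesssim\delta^{1+\frac1n}+\mu^{1+\frac1{n+1}}\lesssim\eta.
\end{equation}

\emph{Step 2: comparison of two radii.}
Choose probability densities $\psi_1$ and $\psi_2$ supported in $[\tau,2\tau]$ and $[L-\tau,L]$, with $C^1$ norms $\lesssim1$. Put
$$I_i=\int\psi_i(d)\,d^{1-n}e\,dm,\qquad F_i(t)=\int_t^\infty\psi_i(z)z^{1-n}dz.$$
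Taylor's formula and \eqref{eq:esmall} give
$$
I_i=\int\bigl(F_i(r)-F_i(d)\bigr)dm+O(\eta)=\omega_n\int t\psi_i(t)\bigl(D(p,t)-\tilde D(0,t)\bigr)dt+O(\eta).
$$
Let $\psi(t)=\int_0^t(\psi_1-\psi_2)\ge0$. Multiply \eqref{eq:radial} by $\psi(d)d^{1-n}$ and integrate by parts. By \eqref{eq:lapd} and \eqref{eq:esmall}, the term containing $\bD d-\frac{n-1}dm$ is $O(\eta)$. Hence $I_2\ge I_1-O(\eta)$.

Let $\langle\cdot\rangle_i$ be the average against $t\psi_i\,dt$, and let $q=\int t\psi_1/\int t\psi_2\le4\tau$. We have $\langle D\rangle_1\ge-C\delta$. By \eqref{eq:tildeD} and Bishop--Gromov monotonicity, $\langle\tilde D\rangle_1\le\langle\tilde D\rangle_2+C\delta+O(\eta)$. Therefore
$$\langle D\rangle_2\ge(1-q)\langle\tilde D\rangle_2-C\tau\delta-O(\eta).$$
Now use \eqref{eq:tildeD} and the inequality $D(p,1)\ge\langle D\rangle_2-C\tau\delta$ from (F1).
\end{proof}

In the opposite direction, an average over centres is enough for our purposes.

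\begin{proposition}\label{prop:lower}
For a $\delta$-chart and $0<\rho\le\frac1{10}$,
$$\int_{|y|<1/10}\int_0^\rho t^n\bigl(D(y,t)-\tilde D(y,t)\bigr)\,dt\,dy\lesssim\eta.$$
\end{proposition}

\begin{proof}
Fix $y$, and put $r=\tilde d(y,\cdot)$ and $e=(d_y-r)_+$. Then $e\lesssim r^\theta$. On $\{e>0\}$ we have $\langle\nabla r,\nabla e\rangle\le|\nabla r|(1-|\nabla r|)\lesssim w$. Define $\Psi(r)$ by $\Psi'=r^{1-n}(\frac15-r)_+^2$. Then
$$\Delta\Psi=a^{ij}\partial_{ij}\Psi\le-r^{1-n}(\tfrac15-r)_++Cwr^{-n}.$$
Integrating by parts against $e$ gives
$$\int_{r<1/10}e\,dm\lesssim\int w\,r^{\theta-n}\,dm.$$
To justify this at the pole, replace $\Psi'$ by a multiple of $r$ on $\{r<t\}$. That region contributes $\lesssim t^{\theta-n}t^{n\theta}$, which tends to zero with $t$.

Since $r^{\theta-n}$ is integrable in $y$, the integral in $y$ of the right side is $\lesssim\eta$. It remains to use $(\rho-r)_+-(\rho-d_y)_+\le e\,\mathbf 1_{\{r<\rho\}}$, the identity $\int(\rho-d_y)_+dm=\int_0^\rho|B_y(t)|\,dt$, and $\|m-\tilde m\|\lesssim\eta$.
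\end{proof}

\section{Geometric applications}\label{sec:app}

\subsection{Volumes of metric balls}

\begin{theorem}\label{thm:balls}
There are $\alpha(n),C(n)>0$ such that, for a noncollapsed $\RCD(K,n)$ space and $\sigma\in\mathbb R$, the following are equivalent.
\begin{enumerate}
\item $\Sc\ge\sigma$ almost everywhere.
\item $R\ge\sigma$ almost everywhere.
\item Inequality \eqref{eq:main} holds for all $p$, all positive $\Lambda\ge\max\{|K|,|\sigma|\}$ and all $r\le\Lambda^{-1/2}$.
\item $\Sc\ge\sigma$ everywhere.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications $(3)\Rightarrow(4)\Rightarrow(1)$ are clear.

$(2)\Rightarrow(3)$. Put $\delta=\Lambda r^2$ and rescale the ball to radius one. We may assume that $\delta$ is small, since otherwise Bishop's inequality gives \eqref{eq:main} with a large $C$. We may also assume that $D(p,1)\le\delta$, since otherwise there is nothing to prove. The last error in Proposition~\ref{prop:upper} is at most $C_0\tau^{-C_0}\delta\sqrt s$ for some $C_0(n)$. Take $s=\delta^\beta$ and $\tau=\delta^\alpha$, where $\alpha=\beta/(2C_0+2)$. Both errors are then at most $C\delta^{1+\alpha}$.

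$(1)\Rightarrow(2)$. Fix $\sigma'<\sigma$. Almost every point has Euclidean tangent cone and is a density point of one of the sets
$$A_k=\Bigl\{y: D(y,t)\ge\frac{\sigma't^2}{6(n+2)}\ \text{ for all }t\le1/k\Bigr\}.$$
There are countably many local harmonic maps $v$ to $\mathbb R^n$ such that, at almost every point, one of them has invertible Gram matrix \cite{BPS}. Fix a point $p$ with all these properties, and a corresponding $v$. We may assume that $p$ is a Lebesgue point of the Gram matrix, of $\nabla^2v^i(\nabla v^k,\nabla v^l)$, of $\langle\nabla^2v^i,\nabla^2v^j\rangle$ and of $\Ric(\nabla v^i,\nabla v^j)$. We may also assume that the singular parts of $\bRic(\nabla v^i,\nabla v^j)$ have density zero at $p$.

Divide distances by a small number $\lambda$. Put $u=\lambda^{-1}\bar a^{-1/2}(v-v(p))$, where $\bar a$ is the mean Gram matrix of $v$ on the original ball $B_p(\lambda)$. By the Poincar\'e inequality, $u$ is a $\delta$-chart with $\tau=\tau_n$ and $\delta=M\lambda^2$, where $M$ does not depend on $\lambda$.

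Fix $s$ and let $\lambda\to0$. Both terms in the definition of $Z$, divided by $\lambda^2$, converge uniformly to the same constant. So \eqref{eq:rictilde} gives
$$\tilde R=\lambda^2R(p)+o(\lambda^2)+O(\lambda^2M\sqrt s).$$
Now apply Proposition~\ref{prop:lower} and the upper bound in Lemma~\ref{lem:smooth}. The centres outside $A_k$ have measure $o(1)$ and satisfy $D\ge-C\delta$. After division by $\lambda^2$, we obtain in the limit
$$(\sigma'-R(p))\rho^{n+3}\le CM(\rho^{n+5}+\sqrt s).$$
Let $s\to0$, then $\rho\to0$, and finally let $\sigma'\to\sigma$ along a sequence.
\end{proof}

\begin{corollary}\label{cor:stable}
Let $(X_j,p_j)$ be noncollapsed $\RCD(K,n)$ spaces with $\Sc\ge\sigma$ almost everywhere and $|B_{p_j}(1)|\ge v>0$. Then a subsequence converges, and every limit is a noncollapsed $\RCD(K,n)$ space with $\Sc\ge\sigma$ at every point.
\end{corollary}

\begin{proof}
By (F1), a subsequence converges and \eqref{eq:main} passes to the limit.
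\end{proof}

\subsection{Total volume estimate}

\begin{theorem}\label{thm:sphere}
For every $K$ there is $\delta(n,K)>0$ with the following property. If a noncollapsed $\RCD(K,n)$ space satisfies $d_{GH}(X,\mathbb S^n)\le\delta$, $\Sc\ge n(n-1)$ almost everywhere, and $|X|\ge|\mathbb S^n|$, then $X$ is isometric to $\mathbb S^n$.
\end{theorem}

\begin{proof}
Suppose that a sequence of counterexamples converges to $\mathbb S^n$. We omit its index, and the symbols $O$ and $o$ now refer to this sequence. By Theorem~\ref{thm:balls}, $R\ge n(n-1)$.

Let $u_0,\dots,u_n$ be the first nonconstant eigenfunctions, normalized by
$$\Delta u_a=-(n+\kappa_a)u_a,\qquad\fint u_au_b=\frac{\delta_{ab}}{n+1}.$$
They are uniformly Lipschitz. By spectral convergence \cite{AH}, $\kappa\to0$ and, along a subsequence, the $u_a$ converge uniformly and in $W^{1,2}$ to orthonormal coordinate functions. Honda and Peng \cite{HP} proved that $u/|u|\colon X\to\mathbb S^n$ is eventually a homeomorphism. Put
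$$
\gamma_{ab}=\langle\nabla u_a,\nabla u_b\rangle,\quad H_{ab}=\gamma_{ab}+u_au_b-\delta_{ab},\quad B_a=\nabla^2u_a+u_ag,\quad\partial_a=\langle\nabla u_a,\nabla\,\cdot\,\rangle.
$$
Then $H$ is bounded and tends to zero in $L^2$.

The matrix $I+H$ is the Gram matrix of the $n+1$ vectors $U_a=(\nabla u_a,u_a)$ in $TX\oplus\mathbb R$. Expanding its inverse where $|H|\le\frac12$, we see that every bilinear form $Q$ on this space satisfies
\begin{equation}\label{eq:trace}
\tr Q=\sum_{a,b}(I-H+H^2)_{ab}\,Q(U_a,U_b)+O(|H|^3|Q|).
\end{equation}
Taking $Q$ to be the square of the last coordinate shows that $\zeta=|u|^2-1$ is $O(|H|)$. Note also that $\int\zeta=0$ and $\fint H_{ab}=\kappa_a\delta_{ab}/(n+1)$.

\emph{Step 1: Bochner's formula.}
Let $E=\Ric_0-(n-1)g$, with $\Ric_0$ as in \eqref{eq:ric0} for $\sigma=n(n-1)$. This tensor is bounded and trace-free. Write $E_{ab}=E(\nabla u_a,\nabla u_b)$ and $k_{ab}=\frac12(\kappa_a+\kappa_b)(u_au_b-\gamma_{ab})$. Then
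\begin{equation}\label{eq:bochner}
\nabla H_{ab}=B_a(\nabla u_b)+B_b(\nabla u_a),\qquad
\tfrac12\bD H_{ab}=\bigl(\langle B_a,B_b\rangle+E_{ab}+k_{ab}\bigr)m+\mathbf N_{ab},
\end{equation}
where $\mathbf N$ is a nonnegative matrix-valued measure. Define
$$e=\sum_a\Bigl(\int|B_a|^2+\mathbf N_{aa}(X)\Bigr),\qquad\eta^2=e+|\kappa|^2.$$
The integral of the trace of \eqref{eq:bochner} is
\begin{equation}\label{eq:integrated}
(n-1)\int\tr H=e+\int\sum_aE_{aa}+O(|\kappa|^2).
\end{equation}
By \eqref{eq:trace}, $\sum E_{aa}=O(|H|)$, so $\eta\to0$.

If $\eta=0$, then \eqref{eq:bochner} gives $H=0$ and $E=0$. In that case Bochner's inequality holds with the constant $n-1$, so $X$ is $\RCD(n-1,n)$ by \cite{EKS}, and $X=\mathbb S^n$ by (F1). Hence $\eta>0$. The Poincar\'e and Sobolev inequalities give $\|H\|_{W^{1,2}}=O(\eta)$ and $\int|H|^3=o(\eta^2)$.

\emph{Step 2: a Lipschitz replacement for $H$.}
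Define $P$ by
$$\tfrac12\Delta P_{ab}=E_{ab}+k_{ab}-\fint(E_{ab}+k_{ab}),\qquad\fint P=\fint H.$$
By \eqref{eq:bochner}, the mean subtracted here is $O(\eta^2)$, and $\bD(H-P)$ has total variation $O(\eta^2)$. Duality, as in Lemma~\ref{lem:dirichlet}, bounds $H-P$ in $W^{1,1}$. Since $\Delta P$ is bounded, the heat semigroup estimates give $\|P\|_{W^{1,\infty}}\le C_t\|P\|_1+C\sqrt t$ for $0<t<1$. Thus
\begin{equation}\label{eq:P}
\|H-P\|_{W^{1,1}}=O(\eta^2),\qquad\|P\|_{W^{1,\infty}}=o(1).
\end{equation}
It follows that $G:=\int|\nabla P|^2=\int\langle\nabla P,\nabla H\rangle+o(\eta^2)$, so $G=O(\eta^2)$. Interpolation gives $\|H-P\|_2=o(\eta)$.

The equation for $P$ and \eqref{eq:P} also give $|\int\varphi E_{ab}|\le o(1)\|\varphi\|_{W^{1,1}}$ for $\varphi\in W^{1,2}$. By \eqref{eq:trace}, $\sum E_{aa}=\sum(H-H^2)_{ab}E_{ab}+O(|H|^3)$. Combining these facts, we obtain
\begin{equation}\label{eq:E}
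\Bigl\|\sum E_{aa}\Bigr\|_{W^{-1,2}}=o(\eta),\qquad\int\sum E_{aa}=-\tfrac12G+O(|\kappa|\eta)+o(\eta^2).
\end{equation}

\emph{Step 3: $P$ is almost trace-free.}
Put $T=\tr P$ and $q=\sum\kappa_au_a^2$. By \eqref{eq:integrated} and \eqref{eq:E}, $\sum\kappa_a=O(\eta^2)$. Direct computation now gives, up to errors $o(\eta)$ in $W^{-1,2}$,
\begin{equation}\label{eq:linear}
\tfrac12\Delta T=2q,\qquad\tfrac12\Delta q=-(n+1)q,\qquad\tfrac12\Delta\zeta+(n+1)\zeta=T-q.
\end{equation}
The functions $T,q,\zeta$ are $O(\eta)$ in $W^{1,2}$; for $\zeta$ this follows from the third equation. Pair the first and third equations with $q$, and use the second. Up to $o(\eta^2)$, we find
$$-(n+1)\int Tq=2\int q^2,\qquad\int Tq=\int q^2.$$
Hence $\|q\|_2=o(\eta)$. The squares of the coordinates are linearly independent on $\mathbb S^n$, so $\kappa=o(\eta)$. The first equation then gives $\|T\|_{W^{1,2}}=o(\eta)$.

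\emph{Step 4: $P$ is almost divergence-free and tangential.}
Let $B_{abc}=B_a(\nabla u_b,\nabla u_c)$, so that $\partial_cH_{ab}=B_{abc}+B_{bac}$. Since $\tr B_a=-\kappa_au_a$, formula \eqref{eq:trace} gives
$$\sum_b\partial_bH_{ab}-\tfrac12\partial_a\tr H+\kappa_au_a=O(|H||B|).$$
By \eqref{eq:P}, the same expression with $P$ in place of $H$ is $O(\eta^2)$ in $L^1$ and $o(1)$ in $L^\infty$. It is therefore $o(\eta)$ in $L^2$. By Step 3, $Y_a:=\sum_b\partial_bP_{ab}$ satisfies $\|Y\|_2=o(\eta)$.

We have the identity $(Hu)_a=\frac12\partial_a\zeta+\zeta u_a$. Two integrations by parts give, up to $o(\eta)$,
$$\int u_cY_a=(n+1)\int u_c(Hu)_a=\frac{(n+1)(n+3)}2\int\zeta u_au_c.$$
By spectral convergence, the eigenfunctions with eigenvalue near $2(n+1)$ are within $o(1)$ of the span of the functions $u_au_c$. The other eigenvalues stay away from $2(n+1)$. The last equation in \eqref{eq:linear} therefore yields $\|\zeta\|_{W^{1,2}}=o(\eta)$. Consequently $\|Pu\|_2=o(\eta)$.

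\emph{Step 5: a lower bound for $e$.}
Put $\Gamma_{abc}=\frac12(\partial_cP_{ab}+\partial_bP_{ac}-\partial_aP_{bc})$. The same expression in $H$ equals $B_{abc}$. Expand the square of $B_a-\sum\Gamma_{abc}\nabla u_b\otimes\nabla u_c$, and use $\gamma\le I+H$ and \eqref{eq:P}. Summing over all indices, we get
$$
e\ge\int\sum\Gamma_{abc}^2-o(\eta^2)=\tfrac34G-\tfrac12\int\sum\partial_cP_{ab}\,\partial_bP_{ac}-o(\eta^2).
$$
The adjoint of $\partial_c$ is $-\partial_c+(n+\kappa_c)u_c$, and $[\partial_b,\partial_c]h=u_b\partial_ch-u_c\partial_bh+O(|B||\nabla h|)$. So, for any two entries $f,h$ of $P$,
$$
\int(\partial_cf\,\partial_bh-\partial_bf\,\partial_ch)=(n-1)\int f\,(u_c\partial_bh-u_b\partial_ch)+o(\eta^2).
$$
Take $f=P_{ab}$ and $h=P_{ac}$, sum, and substitute $\sum_cu_c\partial_bP_{ac}=\partial_b(Pu)_a-\sum_c\gamma_{bc}P_{ac}$. After one more integration by parts, Step 4 shows that all terms containing $Y$ or $Pu$ are $o(\eta^2)$. What remains is
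$$\int\sum\partial_cP_{ab}\,\partial_bP_{ac}=-(n-1)\|H\|_2^2+o(\eta^2).$$
Thus
\begin{equation}\label{eq:energy}
e\ge\tfrac34G+\tfrac{n-1}2\|H\|_2^2-o(\eta^2).
\end{equation}

\emph{Step 6: the volume.}
The Jacobian of $u/|u|$ is $|u|^{-n-1}\sqrt{\det(I+H)}$. This map is injective, so the area formula and Steps 3 and 4 give
$$
|\mathbb S^n|\ge\int\frac{\sqrt{\det(I+H)}}{(1+\zeta)^{(n+1)/2}}=|X|+\tfrac12\int\tr H-\tfrac14\|H\|_2^2+o(\eta^2).
$$
Insert \eqref{eq:integrated}, \eqref{eq:E} and then \eqref{eq:energy}:
$$
0\ge2(n-1)(|\mathbb S^n|-|X|)\ge e-\tfrac12G-\tfrac{n-1}2\|H\|_2^2-o(\eta^2)\ge\tfrac14G-o(\eta^2).
$$
Hence $G=o(\eta^2)$. The Poincar\'e inequality gives $\|H\|_2=o(\eta)$, and the same chain of inequalities then gives $e=o(\eta^2)$. Since also $\kappa=o(\eta)$, this contradicts $\eta^2=e+|\kappa|^2>0$.
\end{proof}

\begin{corollary}\label{cor:bray}
There is $\varepsilon(n)>0$ with the following property. If a noncollapsed $\RCD(n-1,n)$ space satisfies $\Sc\ge n(n-1)(1+\varepsilon)$ almost everywhere, where $0\le\varepsilon\le\varepsilon(n)$, then
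$$|X|\le(1+\varepsilon)^{-n/2}|\mathbb S^n|.$$
Equality holds if and only if $X$ is the round sphere of curvature $1+\varepsilon$.
\end{corollary}

\begin{proof}
Suppose that $|X|\ge(1+\varepsilon)^{-n/2}|\mathbb S^n|$. By the compactness and rigidity in (F1), $X$ is as close to $\mathbb S^n$ as we wish when $\varepsilon(n)$ is small. Multiply distances by $\sqrt{1+\varepsilon}$ and apply Theorem~\ref{thm:sphere} with $K=-1$.
\end{proof}

\end{document}
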